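\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hb}{[[\hbar]]}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cl}{Cl}

\title{Unquantizable Coisotropic Subgroups of Poisson Supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

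\begin{abstract}
We construct a finite-dimensional Lie superbialgebra with a coisotropic subalgebra that is not the classical limit of a coideal subalgebra in any quantized enveloping superalgebra. This gives a negative answer, for supergroups, to Drinfeld's problem of quantizing Poisson homogeneous spaces. We deduce that coisotropic subalgebras of ordinary finite-dimensional Lie bialgebras cannot be quantized by universal formulas, even if these are allowed to contain traces. We also obtain a coadjoint orbit of a Lie supergroup that has no equivariant deformation quantization. The obstruction is the square of Kostant's cubic element in a Clifford algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum Homogeneous Spaces}
A quantum group has few Hopf subalgebras, and most of its homogeneous spaces come instead from \emph{coideal subalgebras}. The classical counterpart of a coideal subalgebra is a \emph{coisotropic subalgebra} of a Lie bialgebra $(\g,\delta)$, i.e.\ a Lie subalgebra $\h$ such that
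\[ \delta(\h)\subseteq \h\otimes\g+\g\otimes\h. \]
These are the Lie algebras of the coisotropic subgroups of the Poisson group, and the corresponding quotients are the Poisson homogeneous spaces whose bivector vanishes at the base point.

Drinfeld asked whether every Lie bialgebra can be quantized, and whether this can be done by universal formulas \cite{DrProblems}. Etingof and Kazhdan answered both questions affirmatively \cite{EK1,EK2}, and Geer \cite{Geer} carried their construction over to Lie superbialgebras. The analogous problem for Poisson homogeneous spaces, and in particular for coisotropic subalgebras, also goes back to Drinfeld; see \cite{DrHomog,EKHomog,Ohayon}.

This second problem has been solved for several classes of examples. They include the split homogeneous spaces of \cite{EKHomog}, the symmetric pairs of \cite{Letzter,Kolb}, and a family of coisotropic subalgebras of semisimple Lie algebras \cite{Ohayon}. Ciccoli and Gavarini \cite{CG} developed a duality theory for those coisotropic subgroups that have a quantization. In the other direction, Ohayon \cite{OhayonThesis} found an obstruction in the universal setting at third order, which vanishes on the examples he studied. There are also obstructions, related to invariant connections, if one requires the group action to remain undeformed; we make no such requirement. We know of no example in the literature of a coisotropic subalgebra, super or otherwise, that has no quantization.

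In this paper we give a finite-dimensional super example. The obstruction applies to every quantization of the ambient Lie superbialgebra, and not only to that of Etingof--Kazhdan and Geer.

\subsection{The Example}\label{subsec:example}
Let $\s$ be a complex simple Lie algebra, let $\kappa$ be its Killing form, and let $(e_a)$ be an orthonormal basis. We consider the Lie superalgebra
\[ \g=\C c\oplus I_\s\oplus L_\s\oplus\C N\oplus\C Q. \]
Here $L_\s=\{L_x\}_{x\in\s}$ is an even copy of $\s$, $I_\s=\{I_x\}_{x\in\s}$ is an odd copy, $c$ and $N$ are even, and $Q$ is odd. The non-zero brackets are
\begin{equation}\label{eq:brackets}
\begin{gathered}
{}[L_x,L_y]=L_{[x,y]},\qquad [L_x,I_y]=I_{[x,y]},\\
[I_x,I_y]=\kappa(x,y)\,c,\qquad [Q,I_x]=L_x,\\
[N,Q]=Q,\qquad [N,I_x]=-I_x,\qquad [N,c]=-2c.
\end{gathered}
\end{equation}
We abbreviate $I_a=I_{e_a}$ and $L_a=L_{e_a}$. The tensor
\begin{equation}\label{eq:r}
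r=\sum_a I_a\otimes I_a+\tfrac12(N\otimes c-c\otimes N)
\end{equation}
makes $\g$ a triangular Lie superbialgebra, in which
\[ \h=L_\s\oplus\C Q \]
is a coisotropic subalgebra.

The reason $\h$ has no quantization is as follows. After a twist, a quantization would give an action of $\g$ by derivations on a quantization of a formal symplectic superdisc. This action is inner, so the relations \eqref{eq:brackets} are realized in an associative algebra, and there $c$ is invertible. The $I_a$ then generate a Clifford algebra. The algebra is too small to contain any odd element commuting with $c$ and the $I_a$, and this forces
\[ Q=-\frac{1}{6c^2}\sum_{a,b,d}\kappa([e_a,e_b],e_d)\,I_aI_bI_d. \]
The right-hand side has square $\dim\s/(48c)$, whereas $Q^2=0$.

\begin{remark}
The cubic element and the formula for its square are due to Kostant \cite{Kostant}. The relations \eqref{eq:brackets} that do not involve $N$ are those of the non-commutative Weil algebra of Alekseev and Meinrenken \cite{AM}. The same constant, in the form of the Duflo correction to the Casimir element, underlies Willwacher's example \cite{Willwacher} of a zero of a Poisson structure that does not deform to a character of a given star product. In our example the element $N$ prevents the constant from being absorbed into a central extension or a deformation of $\g$.
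\end{remark}

\subsection{Overview of Results}
Suppose that $\dim\s>3$. The smallest case is $\s=\mathfrak{sl}_3$, where $\g$ has dimension $10|9$ and $\h$ has dimension $8|1$. Our main result is:

\begin{thm}[See Corollary~\ref{cor:coisotropic}]
No quantization of the Lie superbialgebra $\g$ contains a left or right coideal subalgebra quantizing $\h$.
\end{thm}

The subalgebra $\h$ is also the stabilizer of the linear form $\mu\in\g^*$ that takes the coefficient of $c$. This gives a second Poisson homogeneous space, for which the Poisson structure on the supergroup is zero.

\begin{thm}[See Corollary~\ref{cor:orbit}]
The formal neighbourhood of $\mu$ in its coadjoint orbit has no equivariant quantization. This remains true if the action is deformed and $U(\g)$ is replaced by any quantized enveloping superalgebra with zero cobracket.
\end{thm}

A universal formula is one built from the structure tensors by contracting indices. Those of Etingof and Kazhdan contain no traces. For finite-dimensional objects one can allow traces, and this makes a real difference for Poisson manifolds: Kontsevich's formula \cite{Kontsevich} uses them, and no formula without them exists \cite{Dito}. For coisotropic subalgebras they do not help.

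\begin{thm}[See Theorem~\ref{thm:universal}]
There is no universal quantization, with or without traces, of coisotropic subalgebras of ordinary finite-dimensional Lie bialgebras.
\end{thm}

Here a universal formula is required to be valid over every commutative $\C$-algebra. Thus we settle the super form and the universal form of the problem. We do not decide whether each individual coisotropic subalgebra of an ordinary finite-dimensional complex Lie bialgebra can be quantized.

\section{Algebraic Preliminaries}
This section reduces the quantization problem, for a sufficiently rigid Lie superalgebra, to a question about actions by derivations. We fix our terminology in \S\ref{subsec:review} and pass from coideal subalgebras to module algebras in \S\ref{subsec:homog}. In \S\ref{subsec:untwist} we remove the deformation of the coproduct by a twist.

\subsection{Review of Quantized Enveloping Superalgebras}\label{subsec:review}

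\begin{notation}
We work with super vector spaces over $\C$. Subspaces are graded, structure maps are even, and commutators, derivations and permutations of tensor factors follow the Koszul sign rule. We write $\tau$ for the flip of two factors and $\Alt=\sum_\sigma\mathrm{sgn}(\sigma)\sigma$ for alternation. The image of $\Alt$ on $V^{\otimes k}$ is denoted $\Lambda^kV$, and $u\wedge v=\Alt(u\otimes v)$. Note that $u\wedge u\neq0$ when $u$ is odd and non-zero.

A $\C\hb$-module is \emph{topologically free} if it is isomorphic to some $V\hb$. Tensor products of such modules are $\hbar$-adically completed.
\end{notation}

A \emph{Lie superbialgebra} is a Lie superalgebra $\g$ with a $1$-cocycle $\delta\colon\g\to\Lambda^2\g$ such that $\Alt(\delta\otimes\id)\delta=0$. All our Lie superalgebras are finite-dimensional. An even element $\rho\in\Lambda^2\g$ defines a cocycle $\delta_\rho(x)=x\cdot\rho$. The classical Yang--Baxter equation for $\rho$ can be written as
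\begin{equation}\label{eq:cybe}
\Alt(\delta_\rho\otimes\id)(\rho)=0.
\end{equation}
If it holds, then $(\g,\delta_\rho)$ is a Lie superbialgebra, which is called \emph{triangular}.

\begin{defn}
A \emph{quantized enveloping superalgebra} of $\g$ is a topologically free Hopf superalgebra $(H,\Delta,\varepsilon)$ over $\C\hb$ with an isomorphism of Hopf superalgebras $H/\hbar H\cong U(\g)$. Its \emph{cobracket} $\delta$ is the restriction to $\g$ of $\hbar^{-1}(\Delta-\tau\Delta)$ modulo $\hbar$. We then say that $H$ is a \emph{quantization} of $(\g,\delta)$.
\end{defn}

\begin{defn}
Let $\h\subseteq\g$ be a subalgebra. A \emph{coideal subalgebra quantizing $\h$} is a closed $\C\hb$-subalgebra $B\subseteq H$ such that
\begin{enumerate}
\item $B\cap\hbar H=\hbar B$, and the image of $B$ in $U(\g)$ is $U(\h)$;
\item $\Delta(B)\subseteq H\otimes B$ or $\Delta(B)\subseteq B\otimes H$.
\end{enumerate}
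\end{defn}

Let $\Delta_0$ be the coproduct of $U(\g)$. The \emph{cobar complex} of $U(\g)$ has $U(\g)^{\otimes k}$ in degree $k$, with differential
\[ \partial u=1\otimes u+\sum_{i=1}^k(-1)^i(\id^{\otimes(i-1)}\otimes\Delta_0\otimes\id^{\otimes(k-i)})(u)+(-1)^{k+1}u\otimes1. \]
Its cohomology is well known:

\begin{lemma}\label{lem:cobar}
The space of cobar $k$-cocycles is the direct sum of $\Lambda^k\g$ and the space of coboundaries. The same holds in the subcomplex $(\ker\varepsilon)^{\otimes\bullet}$. In particular, an antisymmetric $2$-cocycle lies in $\Lambda^2\g$, and a symmetric $2$-cocycle is a coboundary.
\end{lemma}

For ordinary Lie algebras this can be found in \cite[\S2]{DrQuasi} or \cite[Chapter XVIII]{Kassel}. The super case is the same: symmetrization identifies the coalgebra $U(\g)$ with $S(\g)$, whose cohomology is computed by the Koszul resolution. The last assertion holds because $2$-coboundaries are symmetric.

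\subsection{Formal Homogeneous Spaces}\label{subsec:homog}
For a subalgebra $\h\subseteq\g$, the algebra of functions on the formal homogeneous space is
\[ \cO=\Hom_\C\bigl(U(\g)/\h U(\g),\,\C\bigr). \]
By the Poincar\'e--Birkhoff--Witt theorem, it is a formal power series superalgebra on $(\g/\h)^*$. Evaluation at the origin is evaluation at $1\in U(\g)$. Right multiplication on $U(\g)$ induces an action of $\g$ on $\cO$ by derivations, which identifies the tangent space at the origin with $\g/\h$.

\begin{defn}
A \emph{deformation} of $\cO$ is a topologically free associative unital $\C\hb$-superalgebra $A$ with an isomorphism $A/\hbar A\cong\cO$. It induces the Poisson bracket $\hbar^{-1}[-,-]$ modulo $\hbar$ on $\cO$. We write
\[ \pi_A\in\Lambda^2(\g/\h) \]
for the value of this bivector at the origin.

If $H$ is a quantized enveloping superalgebra of $\g$, then an \emph{$H$-equivariant deformation} is a deformation with an $H$-module algebra structure that reduces to the given action of $U(\g)$ on $\cO$.
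\end{defn}

An equivariant quantization of a formal Poisson homogeneous space means an $H$-equivariant deformation that induces the given Poisson bracket, for some quantization $H$ of the given Lie superbialgebra.

\begin{lemma}\label{lem:coideal}
If $H$ contains a coideal subalgebra $B$ quantizing $\h$, then $\cO$ has an $H$-equivariant deformation $A$ with $\pi_A=0$.
\end{lemma}

\begin{proof}
Let $B^+=B\cap\ker\varepsilon$, and consider the relative tensor product
\[ C=\C\hb\otimes_BH=H/\overline{B^+H}. \]
Choose a subspace $M\subseteq U(\g)$ such that multiplication $U(\h)\otimes M\to U(\g)$ is bijective, and lift $M$ to $H$. Multiplication $B\otimes M\hb\to H$ is bijective modulo $\hbar$, hence bijective. Therefore $C\cong M\hb$ is topologically free, and $C/\hbar C=U(\g)/\h U(\g)$.

By the counit axiom, either coideal condition implies
\[ \Delta(B^+)\subseteq B^+\otimes H+H\otimes B^+. \]
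Thus $C$ is a quotient of $H$ as a right $H$-module coalgebra, and its dual $A=\Hom_{\C\hb}(C,\C\hb)$ is an $H$-equivariant deformation of $\cO$. The image of $1$ in $C$ is grouplike, so evaluation on it is an algebra homomorphism $A\to\C\hb$ that lifts evaluation at the origin. This homomorphism kills commutators, so $\pi_A=0$.
\end{proof}

\subsection{Untwisting}\label{subsec:untwist}
We use Drinfeld's method of twisting order by order \cite{DrQuasi}. By a \emph{twist} of $H$ we mean an even element $F\in1+\hbar(\ker\varepsilon)^{\otimes2}$. We set
\begin{align*}
\Delta_F&=F\,\Delta(-)\,F^{-1},\\
\Phi_F&=(1\otimes F)\,(\id\otimes\Delta)(F)\,(\Delta\otimes\id)(F^{-1})\,(F^{-1}\otimes1).
\end{align*}
Then $(H,\Delta_F,\Phi_F)$ is a quasi-bialgebra. That is, $\Phi_F$ satisfies the pentagon equation, and
\begin{equation}\label{eq:quasi}
(\id\otimes\Delta_F)\Delta_F(u)=\Phi_F\cdot(\Delta_F\otimes\id)\Delta_F(u)\cdot\Phi_F^{-1}.
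\end{equation}
Replacing $F$ by $(1+\hbar^nf)F$, where $n\geq1$, adds $\hbar^n[f,\Delta_0(-)]$ to $\Delta_F$ and $\hbar^n\partial f$ to $\Phi_F$, modulo $\hbar^{n+1}$.

\begin{propn}\label{propn:untwist}
Suppose that
\[ (\Lambda^3\g)^\g=0,\qquad \mathrm{H}^1(\g,\Lambda^2\g)=0,\qquad \mathrm{H}^2(\g,\g)=0. \]
Let $H$ be a quantized enveloping superalgebra of $\g$, with cobracket $\delta$. Then there are a twist $F$ and a homomorphism of Lie superalgebras $j\colon\g\to H$ lifting $\g\subseteq U(\g)$ such that:
\begin{enumerate}
\item $\Phi_F=1$, and $\Delta_F$ is cocommutative;
\item the elements $j(x)$ are primitive for $\Delta_F$;
\item the reduction $\rho$ of $\hbar^{-1}(F-\tau F)$ modulo $\hbar$ lies in $\Lambda^2\g$, and $\delta=\delta_\rho$.
\end{enumerate}
\end{propn}

\begin{proof}
Suppose that $F$ satisfies (1) modulo $\hbar^n$; for $n=1$ we can take $F=1$. We will change $F$ at order $\hbar^n$ so that (1) holds modulo $\hbar^{n+1}$.

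Write $\Phi_F\equiv1+\hbar^n\varphi$ modulo $\hbar^{n+1}$, with $\varphi\in U(\g)^{\otimes3}$. Then $\varphi$ lies in $(\ker\varepsilon)^{\otimes3}$, and the pentagon equation gives $\partial\varphi=0$. By Lemma~\ref{lem:cobar}, after changing $F$ at order $\hbar^n$ we may assume that $\varphi\in\Lambda^3\g$.

Let $\delta_n\colon U(\g)\to U(\g)^{\otimes2}$ be the reduction of $\hbar^{-n}(\Delta_F-\tau\Delta_F)$. Apply $\Alt$ to \eqref{eq:quasi}, with $u$ a lift of $x\in\g$. Since $\Alt$ kills tensors that are symmetric in two adjacent factors, the terms of order $\hbar^n$ give
\[ \tfrac12\Alt\bigl(1\otimes\delta_n(x)\bigr)-\tfrac12\Alt\bigl(\delta_n(x)\otimes1\bigr)=-\Alt(x\cdot\varphi). \]
The left-hand side vanishes, because a cyclic permutation of three factors is even. Hence $\varphi\in(\Lambda^3\g)^\g=0$.

Both $\Delta_F$ and $\tau\Delta_F$ are now coassociative modulo $\hbar^{n+1}$. Subtracting the two coassociativity identities shows that $\partial\delta_n(x)=0$ for $x\in\g$. As $\delta_n(x)$ is antisymmetric, it lies in $\Lambda^2\g$. Moreover,
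\[ \delta_n(uv)=\delta_n(u)\Delta_0(v)+\Delta_0(u)\delta_n(v), \]
so $\delta_n$ is determined by its restriction to $\g$, and this restriction is a Lie algebra $1$-cocycle. By assumption it equals $\delta_{\rho_n}$ for some even $\rho_n\in\Lambda^2\g$. Multiply $F$ on the left by a lift of $1+\hbar^n\rho_n/2$. This makes $\Delta_F$ cocommutative modulo $\hbar^{n+1}$, and it does not change $\Phi_F$ modulo $\hbar^{n+1}$ because $\partial\rho_n=0$. In the limit we obtain a twist satisfying (1).

To prove (2), let $P\subseteq H$ be the Lie superalgebra of primitive elements for $\Delta_F$. It is closed and satisfies $P\cap\hbar H=\hbar P$, so $P/\hbar P$ embeds in the space $\g$ of primitive elements of $U(\g)$. We claim that this embedding is onto. Suppose a lift $\tilde x$ of $x\in\g$ satisfies
\[ \Delta_F(\tilde x)-\tilde x\otimes1-1\otimes\tilde x=\hbar^ny. \]
By (1), the reduction of $y$ is a symmetric cobar $2$-cocycle, hence a coboundary. We can therefore correct $\tilde x$ at order $\hbar^n$ so that it is primitive modulo $\hbar^{n+1}$, and the claim follows. Thus $P$ is a formal deformation of the Lie superalgebra $\g$. It is trivial because $\mathrm{H}^2(\g,\g)=0$, which gives $j$.

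For (3), write $F\equiv1+\hbar f$ modulo $\hbar^2$. The equation $\Phi_F=1$ gives $\partial f=0$, so $\rho=f-\tau f$ lies in $\Lambda^2\g$. Cocommutativity of $\Delta_F$ gives $\delta(x)+[\rho,\Delta_0(x)]=0$, i.e.\ $\delta=\delta_\rho$.
\end{proof}

\begin{cor}\label{cor:untwist}
In the situation of Proposition~\ref{propn:untwist}, let $A$ be an $H$-equivariant deformation of $\cO$. Then there is a deformation $A'$ of $\cO$ on which $\g$ acts by $\C\hb$-linear derivations lifting its action on $\cO$, such that
\[ \pi_{A'}=\pi_A-\bar\rho, \]
where $\bar\rho$ is the image of $\rho$ in $\Lambda^2(\g/\h)$.
\end{cor}

\begin{proof}
Let $A'$ be the module $A$ with the product $u*v=m(F^{-1}(u\otimes v))$, where $m$ is the product of $A$. It is associative because $\Phi_F=1$, and it has the same unit. It is a module algebra for $(H,\Delta_F)$, so the primitive elements $j(x)$ act by derivations. Finally, the commutators in $A'$ and in $A$ differ by $-\hbar\,m(\rho(u\otimes v))$ modulo $\hbar^2$.
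\end{proof}

\section{The Obstruction to Quantization}
From now on $\s$, $\g$, $\h$ and $r$ are as in \S\ref{subsec:example}. We check in \S\ref{subsec:bialg} that $\h$ is a coisotropic subalgebra, and in \S\ref{subsec:cohom} that Proposition~\ref{propn:untwist} applies. In \S\ref{subsec:cubic} we compute the square of the cubic element, which we use in \S\ref{subsec:main} to prove the main result.

\subsection{The Lie Superbialgebra}\label{subsec:bialg}
The span of $c$ and $I_\s$ is a Heisenberg Lie superalgebra $\n$, on which $L_\s$ acts by derivations because $\kappa$ is invariant. The operator that takes $I_x$ to $L_x$ and kills $L_\s$ and $c$ is an odd derivation of $L_\s\ltimes\n$ with square zero. The only identity that is not immediate here is
\[ [L_x,I_y]-[I_x,L_y]=I_{[x,y]}+I_{[y,x]}=0. \]
Adjoining this derivation as $Q$ gives a Lie superalgebra $\g'$. It is $\mathbb{Z}$-graded, with $c$, $I_\s$, $L_\s$, $Q$ in degrees $-2,-1,0,1$, and $\g$ is obtained by adjoining the grading operator $N$. We refer to the eigenvalues of $N$ as \emph{weights}.

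The subspace $\f=\C N\oplus\n$ is a subalgebra, and $\g=\h\oplus\f$ as a vector space.

\begin{lemma}\label{lem:bialg}
The tensor $r$ satisfies the classical Yang--Baxter equation, and $\h$ is a coisotropic subalgebra of $(\g,\delta_r)$. The image $\bar r$ of $r$ in $\Lambda^2(\g/\h)$ is non-degenerate.
\end{lemma}

\begin{proof}
From \eqref{eq:brackets} and \eqref{eq:r} we compute
\begin{gather*}
\delta_r(L_x)=\delta_r(c)=0,\qquad \delta_r(I_x)=\tfrac12\,c\wedge I_x,\qquad \delta_r(N)=-2r,\\
\delta_r(Q)=\sum_aL_a\wedge I_a+\tfrac12\,c\wedge Q.
\end{gather*}
Hence
\[ (\delta_r\otimes\id)(r)=\tfrac12\sum_a(c\otimes I_a-I_a\otimes c)\otimes I_a-r\otimes c. \]
Let $X=\Alt(\sum_ac\otimes I_a\otimes I_a)$. The first term has alternation $X$. So does $r\otimes c$, because its terms containing $c$ twice are killed by $\Alt$. This proves \eqref{eq:cybe}.

The formulas for $\delta_r(L_x)$ and $\delta_r(Q)$ show that $\h$ is coisotropic. Finally, $r$ is visibly non-degenerate as an element of $\Lambda^2\f$, and $\f\cong\g/\h$.
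\end{proof}

\subsection{Vanishing of Cohomology}\label{subsec:cohom}

\begin{propn}\label{propn:cohom}
For every simple $\s$ we have
\begin{enumerate}
\item $(\Lambda^2\g)^\g=0$,
\item $\mathrm{H}^2(\g,\C)=0$,
\item $\mathrm{H}^2(\g,\g)=0$,
\item $\mathrm{H}^1(\g,\Lambda^2\g)=0$.
\end{enumerate}
If $\dim\s>3$, then we also have
\begin{enumerate}
\setcounter{enumi}{4}
\item $(\Lambda^3\g)^\g=0$.
\end{enumerate}
\end{propn}

\begin{proof}
Call a cochain \emph{reduced} if it is $\s$-equivariant, has weight zero, and vanishes whenever one of its arguments lies in $L_\s$. Every cohomology class of degree at most $2$ with finite-dimensional coefficients has a reduced representative. Indeed, by Whitehead's lemmas, rows $1$ and $2$ of the Hochschild--Serre spectral sequence \cite{HS} for the subalgebra $L_\s$ vanish, so the class is represented by a cocycle relative to $L_\s$. The components of this cocycle of non-zero weight are coboundaries, by Cartan's formula for the action of $N$.

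(1) The weight zero part of $\Lambda^2\g$ is
\[ (N\wedge L_\s)\oplus\Lambda^2L_\s\oplus(Q\wedge I_\s), \]
which contains no non-zero $\s$-invariants.

(2) The weight zero part of $\Lambda^2(\g/L_\s)$ is $Q\wedge I_\s\cong\s$. Hence every reduced $2$-cochain with values in $\C$ vanishes.

(3) Let $\omega$ be a reduced $2$-cocycle. By weights and Schur's lemma, its only components are
\begin{gather*}
\omega(N,Q)=\alpha_1Q,\qquad\omega(N,I_x)=\alpha_2I_x,\qquad\omega(N,c)=\alpha_3c,\\
\omega(Q,I_x)=\beta_1L_x,\qquad\omega(I_x,I_y)=\beta_2\kappa(x,y)c.
\end{gather*}
Subtracting coboundaries of the maps that rescale $Q$ and $c$, we may assume that $\beta_1=\beta_2=0$. Then $\omega$ vanishes on $\Lambda^2\g'$, and the cocycle condition says that $\omega(N,-)$ is a derivation of $\g'$. This gives $\alpha_1+\alpha_2=0$ and $\alpha_3=2\alpha_2$, so $\omega(N,-)=\alpha_1\ad N$. Therefore $\omega$ is the coboundary of a map that rescales $N$ and vanishes on $\g'$.

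(4) Let $\eta$ be a reduced $1$-cocycle. The proof of (1) shows that $\eta(N)=0$. By weights and equivariance,
\[ \eta(Q)=\alpha\,N\wedge Q,\qquad \eta(I_x)=\beta\,N\wedge I_x+\sum_{a,b}t(x,e_a,e_b)\,L_a\wedge I_b \]
for a trilinear form $t$ on $\s$, while $\eta(c)$ has no component in $L_\s\wedge c$.

The cocycle condition for $[Q,Q]=0$ gives $\alpha\,Q\wedge Q=0$, so $\alpha=0$. The condition for $[Q,I_x]=L_x$ then gives
\[ 0=Q\cdot\eta(I_x)=\beta\,(N\wedge L_x-Q\wedge I_x)+\sum_{a,b}t(x,e_a,e_b)\,L_a\wedge L_b. \]
Thus $\beta=0$, and $t$ is symmetric in its last two arguments. Taking the component in $L_\s\wedge c$ of the condition for $[I_x,I_y]=\kappa(x,y)c$, we get
\[ t(x,e_a,y)+t(y,e_a,x)=0. \]
A trilinear form that is symmetric under one transposition and antisymmetric under another is zero. Hence $\eta(I_x)=0$, and so also $\eta(c)=0$.

(5) Write $f_{abd}=\kappa([e_a,e_b],e_d)$. The weight zero part of $\Lambda^3\g$ is the direct sum of
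\[ N\wedge\Lambda^2L_\s,\quad N\wedge Q\wedge I_\s,\quad \Lambda^3L_\s,\quad Q\wedge I_\s\wedge L_\s,\quad \C\,Q\wedge Q\wedge c. \]
The first two summands have no non-zero $\s$-invariants, so a $\g$-invariant element has the form
\[ \varphi=\alpha\sum_{a,b,d}f_{abd}\,L_a\wedge L_b\wedge L_d+\beta\sum_aQ\wedge I_a\wedge L_a+\beta'\,Q\wedge Q\wedge c. \]
Let $V\subseteq\Lambda^2L_\s$ be the span of the elements $v_a=\sum_{b,d}f_{abd}L_b\wedge L_d$, which are linearly independent. The component of $I_x\cdot\varphi$ in $I_\s\otimes\Lambda^2L_\s$ is
\[ 3\alpha\sum_aI_{[x,e_a]}\otimes v_a-\beta\sum_aI_a\otimes(L_x\wedge L_a), \]
and this must vanish for all $x$. If $\beta\neq0$, it follows that $V=\Lambda^2L_\s$, which is impossible when $\dim\s>3$. So $\beta=0$, and then $\alpha=0$. Finally, $I_x\cdot(Q\wedge Q\wedge c)$ is a non-zero multiple of $L_x\wedge Q\wedge c$, so $\beta'=0$.
\end{proof}

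\subsection{The Cubic Element}\label{subsec:cubic}
Let $\Cl$ be the Clifford superalgebra over $\C[c,c^{-1}]$ with odd generators $I_a$ and relations $I_aI_b+I_bI_a=\delta_{ab}c$. With $f_{abd}=\kappa([e_a,e_b],e_d)$ as above, define
\[ \sigma_a=-\frac1{2c}\sum_{b,d}f_{abd}\,I_bI_d,\qquad \gamma=-\frac1{6c^2}\sum_{a,b,d}f_{abd}\,I_aI_bI_d, \]
and extend $e_a\mapsto\sigma_a$ to a linear map $x\mapsto\sigma_x$. The following identities are Kostant's \cite{Kostant}, in our normalization.

\begin{lemma}\label{lem:cubic}
We have $[\sigma_x,I_y]=I_{[x,y]}$ and $[\gamma,I_x]=\sigma_x$. Moreover,
\[ \gamma^2=\frac{\dim\s}{48\,c}. \]
\end{lemma}

\begin{proof}
The operator $[I_e,-]$ is the odd derivation that takes $I_b$ to $\delta_{be}c$. Since $f_{abd}$ is totally antisymmetric, we get
\[ [\sigma_a,I_e]=\sum_df_{aed}I_d,\qquad [\gamma,I_e]=-\frac{3c}{6c^2}\sum_{b,d}f_{ebd}I_bI_d=\sigma_e, \]
which are the first two identities.

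In particular, $[\sigma_x,-]$ is the natural action of $x\in\s$ on $\Cl$, under which $\gamma$ is invariant. Hence
\[ [\gamma^2,I_x]=[\gamma,[\gamma,I_x]]=[\gamma,\sigma_x]=0. \]
An element of $\Cl$ killed by all the derivations $[I_e,-]$ lies in $\C[c,c^{-1}]$. So $\gamma^2$ equals its constant term in the basis of ordered monomials in the $I_a$. We have $\gamma=-c^{-2}\sum_{a<b<d}f_{abd}I_aI_bI_d$. The product of two distinct ordered monomials has no constant term, while $(I_aI_bI_d)^2=-(c/2)^3$. Therefore
\[ \gamma^2=-\frac1{8c}\sum_{a<b<d}f_{abd}^2=-\frac1{48c}\sum_{a,b,d}f_{abd}^2. \]
It remains to observe that
\[ -\sum_{a,b,d}f_{abd}^2=\sum_a\tr\bigl((\ad e_a)^2\bigr)=\sum_a\kappa(e_a,e_a)=\dim\s.\qedhere \]
\end{proof}

\subsection{Non-Existence of Quantizations}\label{subsec:main}

\begin{propn}\label{propn:anomaly}
Let $\s$ be any complex simple Lie algebra. Suppose $A$ is a deformation of $\cO$ on which $\g$ acts by $\C\hb$-linear derivations lifting its action on $\cO$. Then $\pi_A$ is degenerate.
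\end{propn}

\begin{proof}
Assume that $\pi_A$ is non-degenerate, so that the Poisson bracket on $\cO$ is symplectic.

\emph{Step 1: invariants.} Since $\g=\h\oplus\f$, we have $\cO\cong\Hom_\C(U(\f),\C)$, where $\f$ acts through right multiplication. A function killed by the ideal $\n\subseteq\f$ factors through $U(\f/\n)=\C[N]$, and so is even. A function killed by $\f$ is constant. We deduce:
\begin{enumerate}
\item[(a)] an odd element of $A[\hbar^{-1}]$ that is killed by $\n$ is zero;
\item[(b)] an element of $A[\hbar^{-1}]$ that is killed by $\f$ lies in $\C((\hbar))$.
\end{enumerate}
For (a), multiply a non-zero element by a power of $\hbar$ so that it lies in $A\setminus\hbar A$, and reduce modulo $\hbar$. For (b), do the same, subtract the resulting constant, and repeat.

\emph{Step 2: a quantum moment map.} Every homogeneous $\C\hb$-linear derivation $D$ of $A$ has the form $[u,-]$ for some $u\in\hbar^{-1}A$ of the same parity. Indeed, the reduction of $D$ modulo $\hbar$ preserves the symplectic bracket, so it is Hamiltonian by the formal Poincar\'e lemma. Thus $D=\hbar^{-1}[u_0,-]+\hbar D_1$ for some $u_0\in A$ and some derivation $D_1$, and we can iterate.

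We may therefore choose an even linear map $\g\to\hbar^{-1}A$, $x\mapsto\hat x$, such that $x$ acts as $[\hat x,-]$. The elements $[\hat x,\hat y]-\widehat{[x,y]}$ of $\hbar^{-1}A$ are central. In particular they are killed by $\f$, so by (b) they form a $2$-cocycle on $\g$ with values in $\hbar^{-1}\C\hb$. By Proposition~\ref{propn:cohom}(2), after adding scalars we may assume that $x\mapsto\hat x$ is a homomorphism of Lie superalgebras.

\emph{Step 3: $\hat c$ is invertible.} Let $x_0\in\cO$ be the reduction of $\hbar\hat x$. It is a Hamiltonian for the vector field $x$, and $\{x_0,y_0\}=[x,y]_0$. The vector fields in $\f$ span the tangent space at the origin, so the form $(x,y)\mapsto[x,y]_0(0)$ is non-degenerate on $\f$. Now $[\f,\f]=\C c\oplus I_\s$, and odd functions vanish at the origin. Hence $c_0(0)\neq0$. It follows that $\hbar\hat c$ is a unit of $A$.

We thus have an algebra homomorphism $\Cl\to A[\hbar^{-1}]$ that takes $c$ to $\hat c$ and $I_a$ to $\hat I_a$. Let $\hat\sigma_x$ and $\hat\gamma$ be the images of $\sigma_x$ and $\gamma$.

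\emph{Step 4: $\hat L_x=\hat\sigma_x$.} The difference $\lambda_x=\hat L_x-\hat\sigma_x$ commutes with $\hat c$. It commutes with each $\hat I_y$ by Lemma~\ref{lem:cubic}, and with $\hat N$ because both terms have weight zero. So it is a scalar, by (b). The map $x\mapsto\sigma_x$ is $\s$-equivariant, which gives
\[ \lambda_{[x,y]}=[\hat L_x,\lambda_y]=0. \]
Since $[\s,\s]=\s$, we conclude that $\lambda=0$.

\emph{Step 5: $\hat Q=\hat\gamma$.} The odd element $\hat Q-\hat\gamma$ commutes with $\hat c$, and
\[ [\hat Q-\hat\gamma,\hat I_x]=\hat L_x-\hat\sigma_x=0. \]
By (a) it is zero. Lemma~\ref{lem:cubic} now gives
\[ 0=\tfrac12[\hat Q,\hat Q]=\hat\gamma^2=\frac{\dim\s}{48}\,\hat c^{-1}, \]
which is a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Suppose $\dim\s>3$, and let $H$ be any quantized enveloping superalgebra of $\g$. Its cobracket is $\delta_\rho$ for a unique $\rho\in\Lambda^2\g$. For every $H$-equivariant deformation $A$ of $\cO$, the element $\pi_A-\bar\rho$ of $\Lambda^2(\g/\h)$ is degenerate.
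\end{thm}

\begin{proof}
By parts (3), (4) and (5) of Proposition~\ref{propn:cohom}, Proposition~\ref{propn:untwist} applies and provides $\rho$. It is unique by part (1). Now apply Proposition~\ref{propn:anomaly} to the deformation $A'$ of Corollary~\ref{cor:untwist}.
\end{proof}

\begin{cor}\label{cor:coisotropic}
Suppose $\dim\s>3$. Then no quantization of $(\g,\delta_r)$ contains a coideal subalgebra quantizing the coisotropic subalgebra $\h$.
\end{cor}

\begin{proof}
Otherwise Lemma~\ref{lem:coideal} gives an equivariant deformation with $\pi_A=0$. In Theorem~\ref{thm:main} we have $\rho=r$, so $\bar r$ is degenerate. This contradicts Lemma~\ref{lem:bialg}.
\end{proof}

Let $\mu\in\g^*$ be the coefficient of $c$. The form $\mu([-,-])$ pairs $N$ with $c$ and $I_\s$ with itself, and its kernel is $\h$. Thus $\cO$ is the algebra of functions on the formal neighbourhood of $\mu$ in its coadjoint orbit. With the Kirillov--Kostant--Souriau bracket, this is a Poisson homogeneous space for the Lie superbialgebra $(\g,0)$.

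\begin{cor}\label{cor:orbit}
Suppose $\dim\s>3$, and let $H$ be any quantization of $(\g,0)$. Then no $H$-equivariant deformation of $\cO$ induces the Kirillov--Kostant--Souriau bracket.
\end{cor}

\begin{proof}
This bracket is non-degenerate, and in Theorem~\ref{thm:main} we have $\rho=0$.
\end{proof}

\begin{remark}
For $\s=\mathfrak{sl}_2$, where $\g$ has dimension $5|4$, Proposition~\ref{propn:anomaly} still applies. It shows that the formal orbit has no quantization on which $\g$ acts by derivations. The hypothesis $\dim\s>3$ is used only to reduce an arbitrary $H$ to this case.
\end{remark}

\appendix
\section{Universal Formulas}
Here we deduce a statement about ordinary Lie bialgebras from Corollary~\ref{cor:coisotropic}. The argument uses the familiar principle that a tensor identity which holds in all dimensions also holds for super vector spaces. We prove the form of this principle that we need in \S\ref{subsec:graphs} and apply it in \S\ref{subsec:universal}.

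\subsection{Identities between Contractions}\label{subsec:graphs}

\begin{defn}
Let $R$ be a commutative $\C$-algebra. A \emph{coisotropic pair} of rank $(p,q)$ over $R$ is a Lie bialgebra structure on $\h\oplus\m=R^p\oplus R^q$ for which $\h$ is a coisotropic subalgebra.
\end{defn}

The bracket and cobracket have finitely many components with respect to this decomposition, which we call the \emph{structure tensors}. A \emph{graph} is a scheme for building a tensor from copies of the structure tensors and of $\id_\h$ and $\id_\m$, by permuting indices and contracting upper with lower indices of the same type. Its vertices are the copies of the structure tensors. Directed cycles, i.e.\ traces, are allowed. So are the two circles without vertices, whose values are $p$ and $q$.

Each axiom of a coisotropic pair, including antisymmetry and coisotropy, is the vanishing of a linear combination $Z_i$ of connected graphs, all having one vertex or all having two. Graphs can also be evaluated, using the sign rule, on a finite-dimensional Lie superbialgebra with a coisotropic subalgebra and a complement. The $Z_i$ vanish there too.

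\begin{lemma}\label{lem:transfer}
Let $P$ be a finite $\C$-linear combination of graphs with the same free indices. If $P$ vanishes on all coisotropic pairs over all commutative $\C$-algebras, then it vanishes on every finite-dimensional complex Lie superbialgebra with a coisotropic subalgebra and a complement.
\end{lemma}

\begin{proof}
Let $\mathcal{J}$ be the span of the formal combinations of graphs obtained by contracting some $Z_i$ with a graph that has no vertexless circles. Write $P=\sum_{k,l}p^kq^lP_{kl}$, where the $P_{kl}$ have no vertexless circles. It suffices to show that each $P_{kl}$ lies in $\mathcal{J}$.

Fix $p$ and $q$, and let $W$ be the vector space of all possible values of the structure tensors, with no axioms imposed. Let $R$ be the quotient of $\C[W]$ by the ideal generated by the entries of the $Z_i$. Applying the hypothesis to the tautological pair over $R$, we find that
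\[ P(w)=\sum_iP_i(w)\bigl(Z_i(w)\bigr)\qquad(w\in W), \]
where each $P_i$ is a polynomial map from $W$ to a space of linear maps between tensor spaces. The $Z_i$ are homogeneous, so we may assume that $\deg P_i+\deg Z_i\leq\deg P$. Since $\mathrm{GL}_p\times\mathrm{GL}_q$ is reductive, we may also assume that the $P_i$ are equivariant.

By the first fundamental theorem of invariant theory \cite{Weyl}, each $P_i$ is then a linear combination of graphs without vertexless circles. By the second fundamental theorem, distinct such graphs with given free indices and a bounded number of vertices define linearly independent functions on $W$, once $p$ and $q$ are large enough. For all large $p$ and $q$ the displayed equation is therefore an identity between formal combinations of graphs, and so $\sum_{k,l}p^kq^lP_{kl}\in\mathcal{J}$. Polynomial interpolation in $p$ and $q$ completes the proof.
\end{proof}

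\subsection{Universal Quantizations}\label{subsec:universal}
In this subsection $\g=\h\oplus\m$ denotes a variable coisotropic pair. We identify enveloping algebras with symmetric algebras by symmetrization.

\begin{defn}
A \emph{universal quantization} of coisotropic pairs consists of formulas for
\begin{itemize}
\item a Hopf algebra structure on $S(\g)\hb$,
\item a left (or right) comodule algebra structure on $S(\h)\hb$ over it,
\item a morphism of comodule algebras $S(\h)\hb\to S(\g)\hb$.
\end{itemize}
In each structure map, the coefficient of each power of $\hbar$, on inputs of given degrees, must be a finite linear combination of graphs that does not depend on the pair. For every coisotropic pair over every commutative $\C$-algebra, the formulas must satisfy the axioms of these structures, reduce to $U(\h)\subseteq U(\g)$ modulo $\hbar$, and induce the given cobracket.
\end{defn}

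\begin{thm}\label{thm:universal}
There is no universal quantization of coisotropic pairs.
\end{thm}

\begin{proof}
Each requirement in the definition, at a given order in $\hbar$ and in given degrees, is the vanishing of a finite linear combination of graphs. By Lemma~\ref{lem:transfer}, the formulas would then satisfy the same requirements for the Lie superbialgebra of \S\ref{subsec:example}, with $\s=\mathfrak{sl}_3$ and $\m=\f$. They would make $S(\g)\hb$ a quantization of $(\g,\delta_r)$. The map $S(\h)\hb\to S(\g)\hb$ is injective modulo $\hbar$, so its image would be a coideal subalgebra quantizing $\h$. This contradicts Corollary~\ref{cor:coisotropic}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A.~Alekseev and E.~Meinrenken, \emph{The non-commutative Weil algebra}, Invent. Math. \textbf{139} (2000), 135--172.

\bibitem{CG} N.~Ciccoli and F.~Gavarini, \emph{A quantum duality principle for coisotropic subgroups and Poisson quotients}, Adv. Math. \textbf{199} (2006), 104--135.

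\bibitem{Dito} G.~Dito, \emph{The necessity of wheels in universal quantization formulas}, Comm. Math. Phys. \textbf{338} (2015), 523--532.

\bibitem{DrQuasi} V.~G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. \textbf{1} (1990), 1419--1457.

\bibitem{DrProblems} V.~G. Drinfeld, \emph{On some unsolved problems in quantum group theory}, Quantum Groups (Leningrad, 1990), Lecture Notes in Math. \textbf{1510}, Springer, 1992, 1--8.

\bibitem{DrHomog} V.~G. Drinfeld, \emph{On Poisson homogeneous spaces of Poisson--Lie groups}, Theoret. and Math. Phys. \textbf{95} (1993), 524--525.

\bibitem{EK1} P.~Etingof and D.~Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math. (N.S.) \textbf{2} (1996), 1--41.

\bibitem{EK2} P.~Etingof and D.~Kazhdan, \emph{Quantization of Lie bialgebras, II}, Selecta Math. (N.S.) \textbf{4} (1998), 213--231.

\bibitem{EKHomog} P.~Etingof and D.~Kazhdan, \emph{Quantization of Poisson algebraic groups and Poisson homogeneous spaces}, Sym\'etries quantiques (Les Houches, 1995), North-Holland, 1998, 935--946.

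\bibitem{Geer} N.~Geer, \emph{Etingof--Kazhdan quantization of Lie superbialgebras}, Adv. Math. \textbf{207} (2006), 1--38.

\bibitem{HS} G.~Hochschild and J.-P. Serre, \emph{Cohomology of Lie algebras}, Ann. of Math. (2) \textbf{57} (1953), 591--603.

\bibitem{Kassel} C.~Kassel, \emph{Quantum Groups}, Graduate Texts in Math. \textbf{155}, Springer, 1995.

\bibitem{Kolb} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. \textbf{267} (2014), 395--469.

\bibitem{Kontsevich} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem{Kostant} B.~Kostant, \emph{A cubic Dirac operator and the emergence of Euler number multiplets of representations for equal rank subgroups}, Duke Math. J. \textbf{100} (1999), 447--501.

\bibitem{Letzter} G.~Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra \textbf{220} (1999), 729--767.

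\bibitem{Ohayon} J.~Ohayon, \emph{Quantization of coisotropic subalgebras in complex semisimple Lie algebras}, preprint, 2010.

\bibitem{OhayonThesis} J.~Ohayon, \emph{Quantification des sous-alg\`ebres de Lie coisotropes}, Ph.D. thesis, Universit\'e Montpellier 2, 2012.

\bibitem{Weyl} H.~Weyl, \emph{The Classical Groups}, Princeton University Press, 1939.

\bibitem{Willwacher} T.~Willwacher, \emph{A counterexample to the quantizability of modules}, Lett. Math. Phys. \textbf{81} (2007), 265--280.

\end{thebibliography}

\end{document}
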